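\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eA}{\exp(-A)}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{conv}{Convention}

\begin{document}

\title[Siegel--Veech constants for all configurations]{Siegel--Veech constants for all configurations of saddle connections of quadratic differentials}
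\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We express the Siegel--Veech constant of every configuration of \^homologous saddle connections, in every connected component of every stratum of quadratic differentials with at most simple poles, through volumes of boundary strata. This extends a formula of Goujard, which requires a cylinder in the configuration. We then prove that at each zero of even order a weighted sum of these constants is an explicit integer. Together the two results give a recursion that removes all zeros of even order from the computation of Masur--Veech volumes.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Saddle connections on half-translation surfaces}
Let $\alpha=(\alpha_1,\dots,\alpha_n)$ be integers $\alpha_j\geq -1$ with sum $4g-4$. The stratum $\cQ(\alpha)$ parametrizes the quadratic differentials of genus $g$ that are not squares and have labeled singularities of these orders. A singularity of order $0$ is a marked point. The complex dimension of the stratum is $d=2g-2+n$. We view its points as flat surfaces $S$ and write $A$ for the area.

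On almost every $S$, parallel saddle connections are \^homologous in the sense of Masur and Zorich \cite{MZ}. Their periods then stay proportional under small deformations, and the ratio of the longer to the shorter is $1$ or $2$.

\subsection{Configurations and their boundary strata}
Cut $S$ along all the saddle connections in one direction. We call the resulting components \emph{pieces}, and the combinatorial type $\cC$ of the decomposition a \emph{configuration}. The precise definition, and that of the symmetry group $\Aut\cC$, are in \S\ref{ss:conf}.

If a boundary circle $f$ of a piece has corner angles $k_1\pi,\dots,k_r\pi$, put
\[\kappa_f=(k_1-1)+\dots+(k_r-1).\]
A piece $Y$ is either a cylinder or has all $\kappa_f>0$. In the second case, replace each circle $f$ by a singularity of angle $\kappa_f\pi$. This defines the \emph{boundary stratum} of $Y$. It is a stratum $\cH(\beta_Y)$ of Abelian differentials if $Y$ has trivial holonomy, and a stratum $\cQ(\alpha_Y)$ otherwise.

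\subsection{Counting saddle connections}
Let $N(S,\cC,L)$ be the number of directions of type $\cC$ whose shortest saddle connection has length at most $L$. Let $N_{cyl}(S,\cC,L)$ count the cylinders of width at most $L$ in directions of type $\cC$. Let $N_{area}(S,\cC,L)$ count the same cylinders, each weighted by its fraction of the area. The Siegel--Veech constants are the limits
\[c_*(\cC)=\lim_{L\to\infty}\frac{N_*(S,\cC,L)\,A(S)}{\pi L^2}.\]
They exist and are constant almost everywhere on each connected component of the stratum \cite{EM,Ve2,Vo}. A cylinder is \emph{thin} or \emph{thick} according as its width is once or twice the length of the shortest saddle connection in its direction.

\subsection{Principal results}
We use the volume normalizations of \cite{EMZ,AEZ,G}, and weight each surface by the inverse of the order of its automorphism group. For a stratum or a component of complex dimension $d$, put
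\begin{equation}\label{eq:Z}
Z(\cQ)=\frac{(d-1)!}{2^{d+1}}\Vol\cQ_1,\qquad Z(\cH)=\frac{(d-1)!}{2}\Vol\cH_1 .
\end{equation}
To a piece $Y$ that is not a cylinder we associate in \S\ref{ss:bord} a finite cover $\cB_Y$ of its boundary stratum, by labeling horizontal separatrices. Its volume is
\begin{equation}\label{eq:ZB}
Z(\cB_Y)=Z(\cQ(\alpha_Y))\prod_{f\subset\partial Y}\kappa_f
\quad\text{or}\quad
Z(\cB_Y)=Z(\cH(\beta_Y))\prod_{f\subset\partial Y}\frac{\kappa_f}{2}.
\end{equation}
Let $\cB(\cC)=\prod_Y\cB_Y$, so that $Z(\cB(\cC))=\prod_YZ(\cB_Y)$. An empty product equals $1$.

\begin{theorem}\label{th:main}
Let $\cC$ be any configuration for a connected stratum $\cQ(\alpha)$, with $q_1\geq0$ thin and $q_2\geq0$ thick cylinders. Put $m=2$ if two pieces have non-trivial holonomy, and $m=1$ otherwise. Then
\begin{gather}
c(\cC)=\frac{d-1}{2m^2\,|\Aut\cC|}\cdot\frac{Z(\cB(\cC))}{Z(\cQ(\alpha))},\label{eq:main}\\
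c_{cyl}(\cC)=\Bigl(q_1+\frac{q_2}{4}\Bigr)c(\cC),\qquad c_{area}(\cC)=\frac{c_{cyl}(\cC)}{d-1}.\label{eq:cyl}
\end{gather}
If the stratum is not connected, gluing the pieces assigns a component of $\cQ(\alpha)$ to each component of $\cB(\cC)$. The formulas then hold for every component $\cQ$ of $\cQ(\alpha)$, with $\cB(\cC)$ replaced by the union of the components assigned to $\cQ$.
\end{theorem}

The main theorem of Goujard \cite[Theorem 1]{G} treats the case $q_1+q_2\geq1$ of a connected stratum. Our second result concerns the configurations left out there, and it contains no volumes.

Let $z$ be a singularity of even order. For a saddle connection $\gamma$ define
\[\nu_z(\gamma)=\begin{cases}
1&\text{if exactly one end of $\gamma$ is at $z$,}\\
2&\text{if both ends are at $z$ and make an angle in $2\pi\Z$,}\\
0&\text{otherwise.}\end{cases}\]
Let $\nu_z(\cC)$ be the value of $\nu_z$ on a shortest saddle connection of $\cC$.

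\begin{theorem}\label{th:sum}
Let $z$ be a singularity of even order $2w-2$. In every connected component of $\cQ(\alpha)$,
\begin{equation}\label{eq:sum}
\sum_{\cC}\nu_z(\cC)^2\,c(\cC)=w\,(2g-3+n).
\end{equation}
\end{theorem}

The individual terms of \eqref{eq:sum} depend on the stratum, see \S\ref{s:ex}. Substituting \eqref{eq:main} and summing over the components gives
\begin{equation}\label{eq:rec}
2w\,Z(\cQ(\alpha))=\sum_{\cC}\frac{\nu_z(\cC)^2}{m(\cC)^2\,|\Aut\cC|}\,Z(\cB(\cC)).
\end{equation}
Theorem \ref{th:rec} in \S\ref{s:rec} evaluates this sum explicitly. Every quadratic stratum that appears on the right has fewer singularities of even order than $\cQ(\alpha)$. So the volumes of all strata, and all the constants \eqref{eq:main} of connected strata, reduce to volumes of Abelian strata and of strata with odd orders only.

Theorem \ref{th:sum} has no analogue when all orders are odd.

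\begin{corollary}\label{cor:arith}
In a connected stratum, $c(\cC)\in\Q$ if $\nu_z(\cC)\neq0$ for some singularity $z$ of even order, and $c(\cC)\in\pi^{-2}\Q$ otherwise. In particular, if all orders are odd, no rational combination of the $c(\cC)$ is a non-zero rational number.
\end{corollary}

We do not evaluate the volumes of odd strata here. Nor do we list, for disconnected strata, which boundary components are assigned to which component.

\subsection{Historical remarks}
Eskin, Masur and Zorich \cite{EMZ} related Siegel--Veech constants to volumes for Abelian differentials. For quadratic differentials, the configurations were classified in \cite{MZ}, and Athreya, Eskin and Zorich \cite{AEZ} found the constants in genus zero. Goujard \cite{G} treated the configurations with cylinders in all genera, including those of hyperelliptic components. Chen, Goujard and M\"oller \cite{CGM} extended the formula for $c_{area}$ to affine invariant submanifolds without relative periods. Rafi and Zorich \cite{RZ} recently applied Goujard's formula to strata with many poles. We know of no general formula in positive genus for configurations without cylinders.

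The model for Theorem \ref{th:sum} is a theorem of Chen, M\"oller, Sauvaget and Zagier \cite{CMSZ} on Abelian differentials. It says that the homology classes of saddle connections joining zeros of orders $m_1$ and $m_2$ have Siegel--Veech constant $(m_1+1)(m_2+1)$. They deduce this from a volume recursion proved with shifted symmetric functions, and they note that proportionality to the cone angles fails for quadratic differentials. We argue in the opposite order: \eqref{eq:sum} comes from an integration by parts on the stratum, and the recursion follows.

A recursion obtained by merging zeros of quadratic differentials was asked for in \cite{CMS}; see also \cite[\S1.1]{DGY}. The odd strata, where ours terminates, are studied in \cite{CMS,DGY,MP1,MP2}. The algorithm of Eskin and Okounkov \cite{EO2,G2} computes the volume of any given stratum by counting covers.

Our proofs use the zippered rectangles of Veech \cite{Ve1} (see \cite{BL} for quadratic differentials) and the norm of Avila, Gou\"ezel and Yoccoz \cite{AGY,AG}. The vector field of \S\ref{s:sum} was suggested by the curvature formula for the height pairing \cite{H}, although that formula is not used.

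\subsection{Structure of the paper}
Section \ref{s:pre} fixes definitions and normalizations. Section \ref{s:SV} proves Theorem \ref{th:main} and Corollary \ref{cor:arith}, and Section \ref{s:sum} proves Theorem \ref{th:sum}. Section \ref{s:rec} gives the explicit recursion. Section \ref{s:ex} tests the results against known values.

\section{Preliminaries}\label{s:pre}

\subsection{Choice of normalization}
Let $(\hat S,\omega)$ be the orientation double cover of $S$, with involution $\tau$. Let $\hat\Sigma$ be the full preimage of the singular set, poles included. The class $\omega=x+iy$ gives local coordinates in $V\otimes\C$, where $V=H^1_-(\hat S,\hat\Sigma;\R)$.

\begin{conv}\label{conv}
The measure $\mu$ is Lebesgue measure in these coordinates. It gives covolume one to the lattice of classes with values in $\Z\oplus i\Z$ on all saddle connections. We use the same convention for Abelian strata, and for any space $X$ of surfaces we put $Z(X)=\int_X\eA\,\dd\mu$.
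\end{conv}

This agrees with \eqref{eq:Z}. To see it, cut $S$ into a disc along $d+1$ arcs. Then $H_1(\hat S,\hat\Sigma;\Z)$ is the free $\Z[\tau]$-module on the arcs, modulo one relation $(1-\tau)c=0$, where $c$ is a signed sum of a non-empty set of arcs. Its anti-invariant part is therefore the image of $1-\tau$. Hence the lattice of \cite{AEZ,G} is one half of ours, and $\Vol\cQ_1=2d\cdot4^d\mu\{A\leq 1/2\}$. Also $\Vol\cH_1=2d\,\mu\{A\leq1\}$, and in both cases $Z=d!\,\mu\{A\leq1\}$.

\subsection{Surfaces with horizontal boundary}\label{ss:bord}
Consider a compact connected half-translation surface $Y$, possibly with trivial holonomy. Its boundary consists of horizontal \emph{sides}, which meet at \emph{corners} whose angles are positive multiples of $\pi$. The \emph{type} of $Y$ records:
\begin{itemize}
\item the genus and the labeled interior singularities with their orders;
\item the labeled sides, in cyclic order on each boundary circle, and the angles;
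\item whether the holonomy is trivial and, if it is, the unordered partition of the sides into top and bottom sides.
\end{itemize}
A vector $\ell$ of real numbers indexed by the sides is \emph{balanced} if the holonomy is non-trivial, or if its sums over the top sides and over the bottom sides agree.

\begin{lemma}\label{lem:sign}
Cut $Y$ into polygons. A vector $\ell$ extends to the interior edges so that the signed sum around each polygon vanishes if and only if $\ell$ is balanced. An integer vector $\ell$ has an integer extension if and only if it is balanced and has even sum.
\end{lemma}

\begin{proof}
Choose a spanning tree of the adjacency graph of the polygons, and orient the horizontal direction compatibly along it. The edges of the tree can be used to solve all the equations but one. What remains is the sum of all the equations. Every other interior edge enters this sum with coefficient $0$ or $\pm2$, according as the loop that it closes has trivial or non-trivial holonomy.
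\end{proof}

For a positive balanced $\ell$, let $\cN_Y(\ell)$ be the space of surfaces of the type of $Y$ with side lengths $\ell$. Let $\cN_Y^\circ(\ell)$ be the subset of surfaces with no interior horizontal saddle connection. Locally $\cN_Y(\ell)$ is an affine space, directed by the changes of periods that vanish on the sides. Convention \ref{conv} gives it a measure.

Exactly $\kappa_f$ horizontal separatrices leave a boundary circle $f$. If $\kappa_f=0$, then $f$ bounds a cylinder, and a surface in $\cN_Y^\circ(\ell)$ must equal this cylinder.

Suppose that all $\kappa_f>0$. Let $\cB_Y$ be the space of closed surfaces in the boundary stratum whose horizontal separatrices at the new singularities are identified with those of $Y$. The identification must respect the cyclic orders. For trivial holonomy it must also respect the orientations, once we have decided which sides of $Y$ are the top ones. Counting the identifications gives \eqref{eq:ZB}. Collapsing the boundary circles identifies the linear part of the period space of $\cN_Y(\ell)$, and its lattice, with those of $\cB_Y$.

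\subsection{Configurations of saddle connections}\label{ss:conf}
A \emph{configuration} is a finite list of types together with a pairing of their sides and a labeling of the vertices created by the gluing. We require that:
\begin{itemize}
\item each type is a cylinder or has all $\kappa_f>0$;
\item the glued surface is connected, with non-trivial holonomy and singularities $\alpha$;
\item the vectors indexed by the pairs of sides that are balanced on every piece form a line, and this line contains a positive vector.
\end{itemize}
Configurations are considered up to relabeling of the sides. The group $\Aut\cC$ consists of the permutations of the sides that preserve all these data, including the labels of the singularities. The glued sides form a graph $G\subset S$.

By Lemma \ref{lem:sign}, the balanced vectors are exactly the restrictions to $G$ of the classes in $V$. So the third condition says that the edges of $G$ have proportional periods, that is, that they are \^homologous \cite[Proposition 1]{MZ}. On almost every $S$, each direction containing a saddle connection thus defines a configuration. A stratum has finitely many configurations.

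\begin{lemma}\label{lem:lattice}
If $G$ has $k$ edges, then exactly $k-1$ pieces, cylinders included, have trivial holonomy. The restrictions to $G$ of the integer classes in $V$ are the integer multiples of a positive vector $\ell^0$. Its smallest entry is the number $m$ of Theorem \ref{th:main}.
\end{lemma}

\begin{proof}
The holonomy of $S$ is non-trivial. By the proof of Lemma \ref{lem:sign}, the signed sums around the polygons of $S$ can therefore be prescribed arbitrarily. So the balance conditions are independent, which gives the first claim.

By Lemma \ref{lem:sign}, the restrictions of integer classes are the balanced integer vectors with even sum on each piece. The adjacency graph of the pieces is connected and has $k$ edges, so at most two pieces have non-trivial holonomy.

If there are two, this graph is a tree. A piece with trivial holonomy has at least two sides, so the tree is a path whose ends are the other two pieces. All entries of a balanced vector are then equal. They must be even, so $m=2$.

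Otherwise, take the balanced vector with smallest entry $1$. Its entries are $1$ and $2$. Its sum is even on each piece with trivial holonomy, and is even over all sides together. So it is even on the remaining piece, if there is one, and $m=1$.
\end{proof}

For a singularity $z$ of even order, with preimages $z^\pm$, put $\epsilon(z^\pm)=\pm1$ and $\epsilon=0$ on the rest of $\hat\Sigma$. Define $e_z\in V$ by
\[e_z(\gamma)=\epsilon(\text{end of }\gamma)-\epsilon(\text{start of }\gamma).\]
On a lift of a saddle connection, $|e_z(\gamma)|=\nu_z(\gamma)$. In particular $\nu_z(\cC)$ is well defined. The classes $e_z$ span the kernel of the intersection form on $V$.

\subsection{The Siegel--Veech formula}
By \cite{Ve2,EM}, the mean of $N_*(S,\cC,L)$ over the surfaces of area $A$ in a component $\cQ$ is $c_*(\cC)\pi L^2/A$; see also \cite[\S2.4]{G}. Under $\eA\,\dd\mu$ the area has a Gamma law with parameter $d$. Hence
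\begin{equation}\label{eq:SV}
\int_{\cQ}N_*(S,\cC,L)\eA\,\dd\mu=c_*(\cC)\,\pi L^2\,\frac{Z(\cQ)}{d-1}.
\end{equation}

\section{Computation of Siegel--Veech constants}\label{s:SV}

\subsection{Volume of the space of pieces}

\begin{proposition}\label{prop:vol}
Suppose that all $\kappa_f>0$, and let $\ell$ be positive and balanced. Then $Z(\cN_Y^\circ(\ell))=Z(\cB_Y)$. More precisely, each component of $\cB_Y$ determines a component of $\cN_Y(\ell)$, and the equality holds separately over each component of $\cN_Y(\ell)$.
\end{proposition}

\begin{proof}
We treat the side lengths $t\ell$ for $t=0$ and $t=1$ together. The case $t=0$ stands for $\cB_Y$.

\emph{Decomposition into rectangles.} Fix one of the labeled horizontal separatrices. Let $I$ be the vertical segment of length $h$ that starts at the same point, at angle $\pi/2$ counterclockwise. Call a surface \emph{$h$-generic} if it has no interior horizontal saddle connection, $I$ exists, and the free end of $I$ lies on no horizontal separatrix. For fixed $h$, the last condition fails only on a null set, because failure forces an imaginary period to equal $h$. So almost every surface in $\cB_Y$ is $h$-generic. Along a fixed sequence $h\to0$, almost every surface in $\cN_Y^\circ(\ell)$ is eventually $h$-generic.

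The horizontal foliation of an $h$-generic surface is minimal. Draw every horizontal separatrix, and both horizontal rays from the free end of $I$, until they meet $I$. This cuts the surface into rectangles whose vertical sides lie on $I$. Let $\Pi$ be the combinatorial type of this picture after the boundary circles are collapsed. There are finitely many possibilities for $\Pi$, independently of $h$. Each side of $Y$ lies between two prescribed consecutive separatrices, so $\Pi$ determines the rectangle that it borders.

The surface is determined by $\Pi$, the lengths $\mathbf y$ of the subintervals of $I$, and the lengths $\mathbf x$ of the drawn segments. The vector $\mathbf y$ ranges over a convex polytope that does not depend on $t$. Whether the surface is $h$-generic depends only on $(\Pi,\mathbf y)$. The top and the bottom of each rectangle have the same length, so $\mathbf x$ ranges over
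\[P_\Pi^t=\{\mathbf x>0:\ D\mathbf x=t\mathbf b\}.\]
Here $D$ depends only on $\Pi$, and $\mathbf b$ only on $\Pi$ and $\ell$. Conversely, any such parameters give a surface with this decomposition.

The decomposition is stable under small deformations, so $(\mathbf x,\mathbf y)$ are local coordinates. The periods are affine functions of them, with linear part independent of $t$. Therefore $\mu$ is a multiple of $\dd\mathbf x\,\dd\mathbf y$, with the same constant for $t=0$ and $t=1$ when both cells are non-empty.

\emph{Types with $P_\Pi^0\neq\emptyset$.} The equation $D\mathbf x=\mathbf b$ has a real solution, by the proof of Lemma \ref{lem:sign} applied to the surface slit along $I$. Adding a large element of $P^0_\Pi$ to this solution and to its negative gives positive vectors $\mathbf x^\pm$ with $D\mathbf x^\pm=\pm\mathbf b$. Then
\[P_\Pi^0+\mathbf x^+\subset P_\Pi^1,\qquad P_\Pi^1+\mathbf x^-\subset P_\Pi^0.\]
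These translations change the area by at most $Ch$, with $C$ independent of $h$. Let $X_h\subset\cN_Y^\circ(\ell)$ be the set of $h$-generic surfaces with $P^0_\Pi\neq\emptyset$. Summing over $\Pi$ gives
\begin{equation}\label{eq:sandwich}
\exp(-Ch)\,Z(\cB_Y)\leq Z(X_h)\leq\exp(Ch)\,Z(\cB_Y).
\end{equation}

\emph{Types with $P_\Pi^0=\emptyset$.} By Stiemke's lemma, some combination of the rows of $D$ is non-negative and non-zero. So some drawn segment has length at most a constant $C'$ throughout $P_\Pi^1$.

Now fix a surface in $\cN_Y^\circ(\ell)$ and let $h\to0$. No separatrix is a saddle connection, so the drawn separatrices become arbitrarily long. Each ray from the free end of $I$ follows a separatrix at distance $h$, possibly after running along some sides, so it becomes arbitrarily long too. Hence almost every surface in $\cN_Y^\circ(\ell)$ eventually lies in $X_h$. Fatou's lemma and \eqref{eq:sandwich} give $Z(\cN_Y^\circ(\ell))\leq Z(\cB_Y)$. The lower bound in \eqref{eq:sandwich} gives equality.

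\emph{Components.} Triangulate any $Y_0\in\cB_Y$ by saddle connections. Between two consecutive horizontal separatrices lies one vertical separatrix. In a triangle containing it, replace the vertex by the horizontal sides that the type prescribes there, with lengths $t\ell$. By Lemma \ref{lem:sign}, a change of size $O(t)$ in the real parts of the edges closes all the polygons.

For small $t>0$ this maps a connected neighborhood of $Y_0$ continuously to $\cN_Y(t\ell)$, which a horizontal stretch identifies with $\cN_Y(\ell)$. An $h$-generic surface in the neighborhood keeps its data $(\Pi,\mathbf y)$ for all sufficiently small $t$. Each cell is convex, and $h$-generic surfaces are dense in $\cB_Y$. So the component of $\cN_Y(\ell)$ that we reach is independent of the choices and locally constant in $Y_0$. Moreover, it contains the cell $(\Pi,t=1)$ whenever $Y_0$ lies in the cell $(\Pi,t=0)$. The preceding argument therefore applies to each component separately.
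\end{proof}

\subsection{Proof of Theorem \ref{th:main}}
Consider the surfaces with a direction of type $\cC$ and an identification of their sides with those of $\cC$. Each such direction has $|\Aut\cC|$ identifications. The edges of $G$ have periods $\pm t\ell^0$, with $t\in\C/\pm1$. By Lemma \ref{lem:lattice}, $\mu$ is the product of Lebesgue measure in $t$ and the lattice-normalized measure on the fibers of $t$. A rotation identifies the fiber with $\prod_Y\cN_Y^\circ(|t|\ell^0)$, with its product measure.

A cylinder of width $a$ is described by a twist in $[0,a)$ and a height $h$. It contributes $\int_0^\infty a\exp(-ah)\,\dd h=1$. By Proposition \ref{prop:vol}, every fiber therefore has mass $Z(\cB(\cC))$ for the weight $\eA$. Let $\zeta_G=\pm mt$ be the period of a shortest edge. For every even integrable function $\varphi$ on $\C$ we get
\begin{equation}\label{eq:dis}
\int\sum_{G\text{ of type }\cC}\varphi(\zeta_G)\eA\,\dd\mu=\frac{Z(\cB(\cC))}{2m^2|\Aut\cC|}\int_\C\varphi .
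\end{equation}
Comparison with \eqref{eq:SV} gives \eqref{eq:main}. The formula for $c_{cyl}$ follows, since a thick cylinder has width at most $L$ exactly when $|\zeta_G|\leq L/2$.

A vertical dilation by $\lambda$ preserves $\cN_Y^\circ(\ell)$. It multiplies areas by $\lambda$ and the measure by $\lambda^{d_Y}$, where $d_Y$ is the complex dimension. So on each fiber the areas of the pieces are independent Gamma variables with parameters $d_Y$. These parameters add up to $d-1$, and $d_Y=1$ for a cylinder. The mean fraction of the area in a given cylinder is thus $1/(d-1)$, which completes \eqref{eq:cyl}.

Finally, a product of components of the spaces $\cN_Y$ glues into a single component of $\cQ(\alpha)$. The last statement of the theorem follows from that of Proposition \ref{prop:vol}. \qed

\subsection{Proof of Corollary \ref{cor:arith}}
The volume of an Abelian or quadratic stratum is a rational multiple of $\pi^\rho$, where $\rho$ is the rank of the intersection form on its period space \cite{EO1,EO2,G2}. Let $\gamma$ be an edge of $G$. The hyperplane $\{v(\gamma)=0\}$ of $V$ is the orthogonal sum of the period spaces of the pieces, and a cylinder contributes rank zero. If some $e_z(\gamma)\neq0$, this hyperplane has the same rank as $V$. Otherwise its rank is smaller by two. Now apply \eqref{eq:main}. \qed

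\subsection{Surfaces with two short directions}
Let $s(S)$ be the length of a shortest saddle connection. Let $s_2(S)$ be the least $L$ such that two saddle connections of length at most $L$ define non-proportional linear forms on $V$. Put $N(S,L)=\sum_\cC N(S,\cC,L)$. The next estimate is standard \cite{EM,EMZ}, and it follows quickly from the above.

\begin{lemma}\label{lem:thin}
As $\eps\to0$, we have $\int_{s_2\leq2\eps}N(S,\eps)(1+A)\eA\,\dd\mu=o(\eps^2)$.
\end{lemma}

\begin{proof}
Consider a fiber with $|\zeta_G|=\lambda\eps$, where $0<\lambda\leq1$. A rotation and a diagonal matrix of determinant one identify it with the fiber $\zeta_G=1$. They preserve the finite measure with weight $(1+A)\eA$. A surface with $s_2\leq2\eps$ is sent to a surface with a saddle connection whose period satisfies $|\mathrm{Re}|\leq2/\lambda$ and $0<|\mathrm{Im}|\leq2\eps^2$. For fixed $\lambda$, a given surface has no such saddle connection once $\eps$ is small. Dominated convergence finishes the proof.
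\end{proof}

\section{Saddle connections at a zero of even order}\label{s:sum}

We construct a vector field of constant divergence for the measure $\eA\,\dd\mu$. Its flux near a short saddle connection $\gamma$ will be proportional to $\nu_z(\gamma)^2$.

Fix a component $\cQ$, and let $\cM\to\cQ$ be the cover on which a horizontal separatrix at $z$ is marked. It is a manifold. We divide its measure by the degree $2w$, so that $Z(\cM)=Z(\cQ)$. Let $z^+$ be the preimage of $z$ at which the marked separatrix points to the right. Then $e=e_z$ is a parallel vector field on $\cM$, and both $e$ and $ie$ preserve $A$. Implied constants depend only on the stratum, unless a subscript says otherwise.

\subsection{An affine bundle}
Let $\hat S^\circ$ be $\hat S$ with $z^\pm$ blown up into circles. The marked separatrix gives points $p^\pm$ on these circles. Let $\Sigma^\circ$ be $\hat\Sigma$ with $z^\pm$ replaced by $p^\pm$.

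Let $E$ be the set of anti-invariant classes $\Lambda\in H^1(\hat S^\circ,\Sigma^\circ;\R)$ that take the value $1$ on the counterclockwise circle around $z^+$. The difference of two such classes vanishes on both circles, so it lies in $V$. Thus $E$ is a flat affine bundle over $\cM$, directed by $V$.

For $v\in V$ and $\Lambda$ in $E$ or in $V$, put $\langle v,\Lambda\rangle=\frac12\int v\wedge\Lambda$, where $v$ is represented by a form that vanishes near $\hat\Sigma$. The class $e$ is the differential of a function equal to $\epsilon$ near $\hat\Sigma$. By Stokes' theorem,
\begin{equation}\label{eq:pair}
\langle e,\Lambda\rangle=-1\quad(\Lambda\in E),\qquad\text{while}\qquad\langle x,y\rangle=A.
\end{equation}

Let $\gamma$ be an oriented saddle connection on $\hat S$. At an end lying at $z^\pm$, choose a real value $\theta$ of the counterclockwise angle from $p^\pm$ to $\gamma$. Use the corresponding arcs to complete $\gamma$ to a path $\gamma^\circ$ with ends in $\Sigma^\circ$. The total angle at $z^\pm$ is $2\pi w$, so the number
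\[L_\gamma(\Lambda)=\Lambda(\gamma^\circ)+\frac{\epsilon(\mathrm{end})\,\theta_{\mathrm{end}}-\epsilon(\mathrm{start})\,\theta_{\mathrm{start}}}{2\pi w}\]
does not depend on these choices. When $S$ moves, both angles change as $\arg\omega(\gamma)$ does. Hence, for a section $\Lambda$ of $E$,
\begin{equation}\label{eq:dL}
(\dd\Lambda)(\gamma)=\dd L_\gamma-\frac{e(\gamma)}{2\pi w}\,\dd\arg\omega(\gamma).
\end{equation}

\subsection{Construction of a section}
For $v\in V\otimes\C$, let $\|v\|_S=\sup_\gamma|v(\gamma)|/|\gamma|$, where $\gamma$ runs over the saddle connections and $|\gamma|$ is the length. This is the norm of \cite{AGY}. Note that $\|e\|\leq2/s$.

\begin{lemma}\label{lem:section}
The bundle $E$ has a locally Lipschitz section $\Lambda$ such that
\[L_\gamma(\Lambda)=O(|\gamma|/s),\qquad\langle x,\Lambda\rangle=O(A/s),\qquad\|\partial_v\Lambda\|=O(\|v\|/s)\]
for all saddle connections $\gamma$ and, almost everywhere, for all $v\in V\otimes\C$.
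\end{lemma}

\begin{proof}
\emph{Charts} (compare \cite{AG}). On the universal cover of $\hat S$, a real class $v$ defines an equivariant function on the lifted singularities. It is $\|v\|$-Lipschitz, since geodesics between singularities are chains of saddle connections. McShane's formula extends it equivariantly, with the same Lipschitz constant. Taking the anti-invariant part of the differential, we represent any $v\in V\otimes\C$ by a closed form of pointwise norm at most $2\|v\|$.

Adding this form to $\omega$ changes the local developing maps by functions with Lipschitz constant at most $2\|v\|$. So there is an absolute constant $r>0$ such that this defines a surface $S+v\in\cM$ with periods $\omega+v$ whenever $\|v\|_S\leq r$. The identity map of the double covers is $(1+O(\|v\|))$-bi-Lipschitz. We take $r$ so small that this constant is at most $2$, and that angular coordinates about the singularities change by less than $\pi/4$. In particular $s$, $s_2$, $A$ and the norm itself change by factors $1+O(\|v\|)$.

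\emph{A measurable section.} All cone angles of $\hat S$ are at least $2\pi$, and closed geodesics have length at least $s$. So a ball of radius less than $s/4$ is a convex disc in which shortest paths are unique, and its area is at least the Euclidean one.

Choose measurably a shortest path $\beta$ from $z^-$ to $z^+$. Disjoint balls centered along $\beta$ show that $|\beta|=O(A/s)$. Push $\beta$ slightly off $\Sigma^\circ$. Intersection with $\beta$, suitably signed, defines a class whose anti-invariant part $\Lambda_0(S)$ lies in $E$.

Let $S'=S+v$ with $\|v\|_S\leq r$. Let $\beta'$ be its chosen path, and let $\Lambda'$ be $\Lambda_0(S')$ transported back to $S$. We claim that, on $S$,
\begin{equation}\label{eq:claim}
\langle x,\Lambda'\rangle=O(A/s),\qquad L_\gamma(\Lambda')=O(|\gamma|/s).
\end{equation}
The first bound holds because $\beta'$ has length $O(A/s)$ on $S$ as well.

For the second, the completing arcs turn by bounded angles. So it suffices to bound the algebraic intersection of $\beta'$ with any saddle connection $\gamma$ of $S$, truncated near its ends. Cut $\gamma$ into $O(|\gamma|/s)$ arcs of length at most $s/100$. On $S'$, each arc lies in a ball of radius at most $s/10$ that either avoids $z^\pm$ or is centered at one of them. By convexity, $\beta'$ meets this ball in a connected set. In the first case this set is empty or separates the ball. In the second case it is a radius, and the arc turns about the center by less than $2\pi$, because it is straight on $S$. So each arc contributes at most $1$ in absolute value. This proves \eqref{eq:claim}.

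It follows that any two of the classes $\Lambda'$ differ by an element of $V$ of norm $O(1/s)$.

\emph{Smoothing.} Let $\Lambda(S)$ be the average of these classes with weight $(r/2-\|v\|_S)_+\,\dd v$. The bounds \eqref{eq:claim} pass to the average. For small $u$, the class $\Lambda(S+u)$ is the average of the same classes with weight $(r/2-\|v-u\|_{S+u})_+\,\dd v$. The two weights differ by $O(\|u\|)$ and vanish for $\|v\|_S>r$. Hence $\|\Lambda(S+u)-\Lambda(S)\|=O(\|u\|/s)$.
\end{proof}

\subsection{A vector field of constant divergence}
Let $T$ be the trace of the endomorphism $v\mapsto\partial_{iv}\Lambda$ of $V$, and put
\[U=\bigl(\langle x,\Lambda\rangle-T\bigr)\,e+i\,\partial_e\Lambda .\]
By Lemma \ref{lem:section}, $T=O(1/s)$ and $\|U\|=O((1+A)/s^2)$.

Mixed derivatives commute, so $\Div(i\,\partial_e\Lambda)=\partial_eT$ in the sense of distributions. Therefore
\[\Div U=\partial_e\langle x,\Lambda\rangle=\langle e,\Lambda\rangle+\langle x,\partial_e\Lambda\rangle=-1+U(A),\]
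by \eqref{eq:pair}. In other words,
\begin{equation}\label{eq:div}
\Div\bigl(\eA\,U\bigr)=-\eA .
\end{equation}

\subsection{Proof of Theorem \ref{th:sum}}
We test \eqref{eq:div} against a cutoff that is stretched horizontally, so that the component of $U$ along $e$ carries little flux.

Fix $K\geq2$ and a smooth non-decreasing function $\chi_0$, equal to $0$ on a neighborhood of $[0,1]$ and to $1$ on $[2,\infty)$. For $\zeta=\xi+i\eta$ put
\[F(\zeta)=\chi_0\Bigl(\eps^{-1}\sqrt{\xi^2/K^2+\eta^2}\Bigr),\qquad\chi(S)=\min_\gamma F(\omega(\gamma)),\qquad\psi(S)=\chi_0\Bigl(\frac{s_2}{2K\eps}\Bigr).\]
Here $\gamma$ runs over the saddle connections. The function $\chi$ is $\chi_0(s/\eps)$ evaluated on the surface compressed horizontally by the factor $K$. So $\chi$ and $\psi$ have Lipschitz constants $O_K(1)$ for the norm $\|\cdot\|$. We have $s\geq\eps$ on the support of $\chi$, and $\chi=1$ where $s\geq2K\eps$.

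The sets $\{s\geq\eps,\ A\leq R\}$ are compact, and $U(A)=O(A/s^2)$. We may therefore integrate \eqref{eq:div} against $\chi$, using a cutoff in $A$ that we then remove. This gives
\begin{equation}\label{eq:flux}
Z(\cQ)=\lim_{\eps\to0}\int\chi\eA\,\dd\mu=\lim_{\eps\to0}\int U(\chi)\eA\,\dd\mu .
\end{equation}
Call a function \emph{negligible} if it is supported in $\{s_2\leq4K\eps\}$ and is
\[O_K\bigl((1+A)\,\eps^{-2}N(S,2K\eps)\bigr).\]
By Lemma \ref{lem:thin}, its integral against $\eA\,\dd\mu$ tends to $0$. The function $(1-\psi)U(\chi)$ is negligible.

Now work on the set $\{s\leq2K\eps<s_2\}$. There all saddle connections of length at most $2K\eps$ are proportional. So the set of shortest saddle connections is locally constant, and $\chi=F(\zeta)$, where $\zeta=\omega(\gamma)$ for any shortest $\gamma$. Lemma \ref{lem:section} gives
\[U(\chi)=\bigl(\langle x,\Lambda\rangle-T\bigr)e(\gamma)F_\xi+(\partial_e\Lambda)(\gamma)F_\eta=W+O\Bigl((1+A)\frac{|F_\xi|}{|\zeta|}\Bigr),\]
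where
\[W=(\partial_e\Lambda)(\gamma)F_\eta-(\partial_{ie}\Lambda)(\gamma)F_\xi .\]
The constant in the error term does not depend on $K$. The function $F_\xi$ is $O(1/(K\eps))$ and is supported in $\{|\xi|\leq2K\eps,\ |\eta|\leq2\eps\}$. Formula \eqref{eq:dis} remains valid, up to the factor $d-1$, with the extra weight $A$. So the error term contributes
\[O\Bigl(\int_\C\frac{|F_\xi|}{|\zeta|}\Bigr)=O\Bigl(\frac{\log K}{K}\Bigr).\]

Write $\theta=\arg\zeta$. On functions of $\zeta$ we have $\partial_e=e(\gamma)\partial_\xi$ and $\partial_{ie}=e(\gamma)\partial_\eta$. By \eqref{eq:dL},
\[W=\partial_e(L_\gamma F_\eta)-\partial_{ie}(L_\gamma F_\xi)+\frac{e(\gamma)^2}{2\pi w}\,\varphi(\zeta),\qquad\varphi=F_\xi\theta_\eta-F_\eta\theta_\xi .\]
Average this over the shortest oriented saddle connections $\gamma$. The first two terms become $\Div X$, where $X$ is the average of $L_\gamma\,(F_\eta\,e-F_\xi\,ie)$. This is a well-defined locally Lipschitz vector field on $\{s_2>2K\eps\}$, supported where $\eps\leq s\leq2K\eps$. It satisfies $X(A)=0$, and $\|X\|=O(\eps^{-2})$ because $L_\gamma=O(1)$. Hence
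\[\int\psi\,\Div X\,\eA\,\dd\mu=-\int X(\psi)\eA\,\dd\mu ,\]
and $X(\psi)$ is negligible.

The last term of $W$, multiplied by $\psi$, differs by a negligible function from
\[\sum_\cC\frac{\nu_z(\cC)^2}{2\pi w}\sum_{G\text{ of type }\cC}\varphi(\zeta_G).\]
Moreover $\int_\C\varphi=\int\dd F\wedge\dd\theta=2\pi$. By Theorem \ref{th:main}, the constant in \eqref{eq:dis} for the component $\cQ$ is $c(\cC)Z(\cQ)/(d-1)$. So \eqref{eq:flux} becomes
\[Z(\cQ)=\frac{Z(\cQ)}{w(d-1)}\sum_\cC\nu_z(\cC)^2c(\cC)+O\Bigl(\frac{\log K}{K}\Bigr).\]
Letting $K\to\infty$ proves \eqref{eq:sum}. \qed

\section{Recursion for the volumes}\label{s:rec}

Let $z$ have order $2w-2$. Let $J$ index the other singularities, and put $\kappa_j=\alpha_j+2$. Take commuting variables $\sigma_j$ with $\sigma_j^2=0$, and write $\sigma_I=\prod_{j\in I}\sigma_j$. Define
\begin{align*}
H_{p_1,\dots,p_r}&=p_1\cdots p_r\sum_{I\subset J}\sigma_I\,Z\bigl(\cH(p_1-1,\dots,p_r-1,\tfrac12\alpha_I)\bigr),\\
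Q_{p_1,\dots,p_r}&=p_1\cdots p_r\sum_{I\subset J}\sigma_I\,Z\bigl(\cQ(p_1-2,\dots,p_r-2,\alpha_I)\bigr),
\end{align*}
where $Z=0$ if the stratum is empty or not defined.

In the sums below, the letters $a$ and $c$ denote positive integers and the letters $b$ denote non-negative integers. Define series in a variable $u$ by
\[\sum_bR_bv^b=\Bigl(1-\sum_{a,c}H_{a+c-1}u^av^c\Bigr)^{-1},\qquad D_b=\sum_{a,a'}H_{a+a'+b-1}u^{a+a'}.\]
Call $j$ even or odd according to the parity of $\alpha_j$. For odd $j$ and $k$, put
\[T_j=\sum_{2b+2b'=\kappa_j-1}R_bD_{b'},\qquad T_{jk}=\sum_{\substack{2b_1+2b_2=\kappa_j-1\\2b_3+2b_4=\kappa_k-1}}R_{b_1}R_{b_3}D_{b_2+b_4}.\]

\begin{theorem}\label{th:rec}
For every stratum $\cQ(\alpha)$ with a singularity of order $2w-2$, the number $2w\,Z(\cQ(\alpha))$ is the coefficient of $u^w\sigma_J$ in $F_1+\dots+F_6$, where
\begin{align*}
F_1&=\sum_{j\in J}\sigma_j\sum_a\sum_{2b<\kappa_j}u^aR_b\,Q_{2a+\kappa_j-2b-2},\\
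F_2&=\frac12\sum_{j\ \mathrm{even}}\sigma_j\sum_{a,a'}\ \sum_{b+b'+c+c'=\kappa_j/2}u^{a+a'}R_bR_{b'}\,H_{a+c-1,\,a'+c'-1},\\
F_3&=\frac1{1-D_0}\sum_{j\ \mathrm{odd}}\sigma_jT_j\sum_au^aQ_{2a-1},\\
F_4&=\frac1{2(1-D_0)}\sum_{a,a'}u^{a+a'}\bigl(4\,Q_{2a-1,\,2a'-1}+Q_{2a-1}Q_{2a'-1}\bigr),\\
F_5&=\sum_{j<k\ \mathrm{odd}}\sigma_j\sigma_k\Bigl(T_{jk}+\frac{T_jT_k}{1-D_0}\Bigr),\\
F_6&=\frac1{(1-D_0)^2}\sum_{a_1,\dots,a_4}u^{a_1+\dots+a_4}H_{a_1+\dots+a_4-2}.
\end{align*}
\end{theorem}

\begin{proof}
We list the terms of \eqref{eq:rec}. The variable $u$ records the angle at $z$ in units of $2\pi$. The variables $\sigma_j$ ensure that each singularity is used once.

Let $\nu_z(\cC)\neq0$. The ratio $e_z(\gamma)/\omega(\gamma)$ is the same for all edges of $G$. So every edge has an end at $z$, and all corners at $z$ have angles in $2\pi\Z$. In particular $G$ is connected and no piece is a cylinder.

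Suppose that the ribbon graph $G$ has $k$ edges, genus $h$, and $n'$ vertices other than $z$. Choose one boundary circle in each of the $k-1$ pieces with trivial holonomy (Lemma \ref{lem:lattice}), and call the other circles \emph{extra}. By Euler's formula there are $2-2h-n'$ extra circles. Define the \emph{excess} of an extra circle as its number of sides, and that of a chosen circle as its number of sides minus two. The excesses are non-negative and add up to $2k-2(k-1)=2$.

Suppose first that another vertex $z'$ has even order. Then $\nu_{z'}(\cC)\neq0$ too, so all edges join $z$ to $z'$ and all angles lie in $2\pi\Z$. Thus $h=0$, all circles are bigons, and one of them is extra. If it bounds a piece with non-trivial holonomy, we get the terms of $F_1$ with $j$ even. Otherwise it is the second circle of a piece with trivial holonomy. Exactly one of the two possible partitions into top and bottom sides then gives $S$ non-trivial holonomy, and we get $F_2$.

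Suppose now that the other vertices have odd order. Call a corner odd if its angle is an odd multiple of $\pi$. Each of these vertices has an odd number of odd corners. Two odd corners are never consecutive on a circle, and a bigon with one odd corner has non-trivial holonomy. So a circle with $r$ odd corners has excess at least $r$, and at least $2r$ if it is extra. Hence each of these vertices has exactly one odd corner. Note also that a triangle without odd corners has non-trivial holonomy. The circles of positive excess must therefore be as follows.
\begin{center}
\small
\begin{tabular}{c|l|l|c}
$(h,n')$&circles of positive excess&reduced graph&term\\\hline
$(0,0)$&two extra monogons&one loop&$F_4$\\
$(0,1)$&an extra bigon&one edge&$F_1$\\
$(0,1)$&a triangle and an extra monogon&an edge and a loop&$F_3$\\
$(0,2)$&a quadrilateral&two edges&$F_5$\\
$(0,2)$&two triangles&two edges separated by a loop&$F_5$\\
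$(1,0)$&a quadrilateral&two loops on a torus&$F_6$
\end{tabular}
\end{center}
All other circles are chosen bigons. The reduced graph is obtained by merging the two sides of each of them. The extra circles in the table have non-trivial holonomy.

Conversely, each picture described here is a configuration. The vector $(\nu_z(\gamma))_\gamma$ is positive and balanced, the holonomy is non-trivial, and there are $k-1$ independent balance conditions.

The weights come from \eqref{eq:ZB}. Restoring the bigons along a loop gives the factor $1/(1-D_0)$. Restoring them along an edge to another vertex, where they occupy an angle $2\pi b$, gives $R_b$. The factor $\nu_z^2/m^2$ equals $4$ if $G$ consists of loops and $m=1$, and equals $1$ in the other cases. Finally, the sums in $F_2$, $F_4$ and $F_6$ run over labeled pictures, on which symmetry groups of orders $2$, $2$ and $4$ act with stabilizers $\Aut\cC$. Dividing by these orders produces the weights $1/|\Aut\cC|$. The other pictures have no symmetries.
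\end{proof}

\section{Examples for strata of small dimension}\label{s:ex}

We take the volumes of quadratic strata from \cite{AEZ} and \cite[\S6.1]{G}. The volumes of $\cH(0)$, $\cH(2)$ and $\cH(1,1)$ are $\pi^2/3$, $\pi^4/120$ and $\pi^4/135$ \cite{EMZ}.

\subsection{$\cQ(2,1,-1^3)$}
Let $z$ be the double zero. Theorem \ref{th:main} gives the following constants for the configurations with $\nu_z\neq0$.
\begin{center}
\begin{tabular}{l|c|c}
configuration&$\nu_z$&$c(\cC)$\\\hline
one saddle connection from $z$ to the simple zero&1&$25/9$\\
two saddle connections from $z$ to the simple zero&1&$2/9$\\
one saddle connection from $z$ to a given pole&1&$1$\\
one loop at $z$ with angles $2\pi,2\pi$&2&$1/2$
\end{tabular}
\end{center}
The weighted sum is $25/9+2/9+3+2=8=w(d-1)$, as Theorem \ref{th:sum} requires. In genus zero the constant for a double zero and a pole is $9/8$ \cite{AEZ}, rather than $1$. So the individual terms are not determined by the orders of the endpoints.

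\subsection{$\cQ(1^4)$}
Six configurations consist of a single saddle connection joining two zeros, and each has $c(\cC)=8/\pi^2$. Six others consist of two disjoint saddle connections, with boundary stratum $\cH(1,1)$, and each has $c(\cC)=128/(9\pi^2)$. The totals $48/\pi^2$ and $256/(3\pi^2)$ agree with those obtained by lifting the constants of \cite{AEZ} from the hyperelliptic quotient $\cQ(1^2,-1^6)$.

\subsection{Volumes}
The table lists the contributions to $2wZ/\pi^4$ in Theorem \ref{th:rec} and the resulting volume. Every volume agrees with the one in \cite[\S6.1]{G}.
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{l|c|cccccc|c}
\text{Stratum}&w&F_1&F_2&F_3&F_4&F_5&F_6&\Vol/\pi^4\\\hline
\cQ(2,1^2)&2&0&0&0&\frac18&\frac3{40}&0&\frac2{15}\\
\cQ(2,1,-1^3)&2&\frac98&0&0&\frac38&0&0&1\\
\cQ(3,2,-1)&2&\frac{49}{180}&0&0&\frac5{24}&\frac3{40}&0&\frac{10}{27}\\
\cQ(8)&5&0&0&0&\frac{49}{45}&0&\frac3{10}&\frac{10}{27}\\
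\cQ(4^2)&3&\frac{25}{18}&\frac{32}{45}&0&\frac{12}5&0&0&\frac45\\
\cQ(4,2,-1^2)&3&\frac{503}{90}&0&\frac1{18}&\frac92&\frac{16}{45}&0&\frac{28}{15}
\end{array}
\]

\begin{thebibliography}{CMSZ}

\bibitem[AEZ]{AEZ} J.~Athreya, A.~Eskin, A.~Zorich, \emph{Right-angled billiards and volumes of moduli spaces of quadratic differentials on $\C\mathrm P^1$}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).

\bibitem[AG]{AG} A.~Avila, S.~Gou\"ezel, \emph{Small eigenvalues of the Laplacian for algebraic measures in moduli space, and mixing properties of the Teichm\"uller flow}, Ann. of Math. 178 (2013).

\bibitem[AGY]{AGY} A.~Avila, S.~Gou\"ezel, J.-C.~Yoccoz, \emph{Exponential mixing for the Teichm\"uller flow}, Publ. Math. IH\'ES 104 (2006).

\bibitem[BL]{BL} C.~Boissy, E.~Lanneau, \emph{Dynamics and geometry of the Rauzy--Veech induction for quadratic differentials}, Ergodic Theory Dynam. Systems 29 (2009).

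\bibitem[CGM]{CGM} D.~Chen, E.~Goujard, M.~M\"oller, \emph{Area Siegel--Veech constants for affine invariant submanifolds of REL zero}, arXiv:2504.03025.

\bibitem[CMS]{CMS} D.~Chen, M.~M\"oller, A.~Sauvaget, \emph{Masur--Veech volumes and intersection theory: the principal strata of quadratic differentials}, arXiv:1912.02267.

\bibitem[CMSZ]{CMSZ} D.~Chen, M.~M\"oller, A.~Sauvaget, D.~Zagier, \emph{Masur--Veech volumes and intersection theory on moduli spaces of Abelian differentials}, Invent. Math. 222 (2020).

\bibitem[DGY]{DGY} E.~Duryev, E.~Goujard, I.~Yakovlev, \emph{Volumes of odd strata of quadratic differentials}, arXiv:2502.13121.

\bibitem[EM]{EM} A.~Eskin, H.~Masur, \emph{Asymptotic formulas on flat surfaces}, Ergodic Theory Dynam. Systems 21 (2001).

\bibitem[EMZ]{EMZ} A.~Eskin, H.~Masur, A.~Zorich, \emph{Moduli spaces of Abelian differentials: the principal boundary, counting problems, and the Siegel--Veech constants}, Publ. Math. IH\'ES 97 (2003).

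\bibitem[EO1]{EO1} A.~Eskin, A.~Okounkov, \emph{Asymptotics of numbers of branched coverings of a torus and volumes of moduli spaces of holomorphic differentials}, Invent. Math. 145 (2001).

\bibitem[EO2]{EO2} A.~Eskin, A.~Okounkov, \emph{Pillowcases and quasimodular forms}, Progr. Math. 253 (2006).

\bibitem[G1]{G} E.~Goujard, \emph{Siegel--Veech constants for strata of moduli spaces of quadratic differentials}, Geom. Funct. Anal. 25 (2015); arXiv:1405.5899.

\bibitem[G2]{G2} E.~Goujard, \emph{Volumes of strata of moduli spaces of quadratic differentials: getting explicit values}, Ann. Inst. Fourier 66 (2016).

\bibitem[H]{H} R.~Hain, \emph{Normal functions and the geometry of moduli spaces of curves}, Handbook of Moduli, Vol.~I (2013).

\bibitem[MZ]{MZ} H.~Masur, A.~Zorich, \emph{Multiple saddle connections on flat surfaces and the principal boundary of the moduli spaces of quadratic differentials}, Geom. Funct. Anal. 18 (2008).

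\bibitem[MP1]{MP1} M.~M\"oller, M.~Prado, \emph{Completed volumes and the DR-cycle}, arXiv:2605.27611.

\bibitem[MP2]{MP2} M.~M\"oller, M.~Prado, \emph{KdV for completed Masur--Veech volumes and the ADGZZ large genus conjecture for REL zero}, arXiv:2612.23334.

\bibitem[RZ]{RZ} K.~Rafi, A.~Zorich, \emph{Asymptotics of Masur--Veech volume of strata of quadratic differentials with many simple poles}, arXiv:2610.28963.

\bibitem[Ve1]{Ve1} W.~Veech, \emph{Gauss measures for transformations on the space of interval exchange maps}, Ann. of Math. 115 (1982).

\bibitem[Ve2]{Ve2} W.~Veech, \emph{Siegel measures}, Ann. of Math. 148 (1998).

\bibitem[Vo]{Vo} Ya.~Vorobets, \emph{Periodic geodesics on generic translation surfaces}, Contemp. Math. 385 (2005).

\end{thebibliography}

\end{document}
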